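\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,cite}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{open}{Open Problem}
\newenvironment{proof}{\noindent{\bf Proof: }}{\hfill$\Box$\medbreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{The Fractional Hadwiger--Debrunner Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of convex sets in $\R^d$ has the $(p,q)$-property if among any $p$ of its members some $q$ share a point. For all fixed $q>d\ge2$, we construct such families whose piercing number, and even fractional piercing number, is at least $p^{(q-1)/(q-d)}/\log^{O(1)}p$. For $q=d+1$ the exponent is $d$, where earlier constructions reached at most $2$. The bound matches an upper bound of Keller, Smorodinsky, and Tardos. It therefore determines, up to logarithmic factors, the worst-case fractional piercing number of convex sets and the worst-case piercing number of polytopes with boundedly many facets. We obtain the same exponent for hyperplane transversals.
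\end{abstract}

\section{Introduction}

A piercing problem asks for a small set of points that meets every member of a family of convex sets. Helly's theorem says that one point is enough in $\R^d$ when every $d+1$ members intersect. Hadwiger and Debrunner~\cite{HD} asked what survives under a weaker hypothesis, the {\it $(p,q)$-property}: among any $p$ members, some $q$ intersect. Alon and Kleitman~\cite{AK} proved that for $q>d$ a bounded number of points is still enough. The best such bound is the {\it Hadwiger--Debrunner number} $\HD_d(p,q)$, and its rate of growth has been open ever since.

The proof of Alon and Kleitman has two stages. The first finds a {\it fractional} piercing set, and the second rounds it using a weak $\epsilon$-net. For fixed $d$ and $q$, the first stage is known to need total weight $O(p^{(q-1)/(q-d)})$~\cite{KST}. This is $O(p^d)$ in the basic case $q=d+1$. Yet, as far as we know, no family in any dimension had been shown to need more than about $p^2$ points.

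We prove that the exponent $(q-1)/(q-d)$ is the true one. In particular,
$$\HD_d(p,d+1)\ge p^d/\log^{O(1)}p .$$
This settles the fractional problem up to logarithmic factors. It also settles the original problem, to the same accuracy, for polytopes with boundedly many facets. For arbitrary convex sets a gap remains, and we do not close it. Our bound would be tight there too if weak $\epsilon$-nets have near-linear size.

A related argument appears in Bern and Eppstein's work on regression depth~\cite{BE}. They take a family of sets, few of which can be cut by any one hyperplane, and deduce from a $(p,q)$-theorem that the family contains a tuple with no hyperplane transversal. This tension also works in the opposite direction. A family that no hyperplane cuts often, but in which transversal tuples cannot be avoided, forces the constant in the $(p,q)$-theorem to be large. We find such a family in the setting of regression, by attaching a short error bar to each of many random data points. Passing to the dual space, where fits become points, turns the error bars into convex sets to be pierced.

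After surveying earlier bounds (Section~\ref{prev}) and fixing notation (Section~\ref{defs}), we show that a sample from any measure of moderate density is very likely to contain a nearly coplanar tuple (Section~\ref{tuples}). We use this to bound the volume of the sequences having no such tuple (Section~\ref{free}). The lower bound follows (Section~\ref{lower}), and we compare it with upper bounds for points (Section~\ref{upper}) and hyperplanes (Section~\ref{hyper}). Open problems appear next to the results that suggest them.

\section{Previous Work}\label{prev}

The argument of Alon and Kleitman~\cite{AK} bounds $\HD_d(p,d+1)$ by roughly $p^{d^2+d}$. Keller, Smorodinsky, and Tardos~\cite{KST} proved the fractional bound quoted above, and deduced that $\HD_d(p,q)$ is at most $p^{d(q-1)/(q-d)}$ times a power of $\log p$. Rubin's smaller weak $\epsilon$-nets~\cite{R1,R2} reduce the factor $d$ in this exponent, to $3/2+o(1)$ in the plane. Alon and Kalai~\cite{AKal} proved the $(p,q)$-theorem for hyperplane transversals that is used in~\cite{BE}.

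On the other side, the weak $\epsilon$-net lower bound of Bukh, Matou\v{s}ek, and Nivasch~\cite{BMN} gives $\HD_d(p,d+1)=\Omega(p\log^{d-1}p)$. Keller and Smorodinsky~\cite{KS1} proved $\HD_2(p,q)\ge p^{1+\Omega(1/q)}$, with exponent $6/5-o(1)$ for $q=3$. They dualized point sets, of the kind built by Balogh and Solymosi~\cite{BS}, that have few points on any line and no large subset in general position. Recently they used higher-dimensional sets of this kind (see also~\cite{SZ}) to reach exponents approaching $2$ for $q=d+1$~\cite{KS2}. These two papers are the closest to ours.

We follow the outline of~\cite{BS,KS1}: show that few subsets of a host configuration avoid coplanar tuples, and then sample the host so sparsely that none of these subsets survives. Those papers use exact coplanarity in an integer grid, and count by the hypergraph container method~\cite{BMS,ST}. Similar counts have been made over finite fields~\cite{RW,CLNZ}, where coplanarity is much more common. We replace exact coplanarity by coplanarity up to an error $\delta$, which is about as common as in a field of order $1/\delta$. The price is that points can now cluster near flats at every scale between $\delta$ and $1$. Section~\ref{tuples} deals with this difficulty. In place of containers we use a conditioning argument for entropy, known from work of Montanari~\cite{M} and of Raghavendra and Tan~\cite{RT}.

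\section{Definitions}\label{defs}

Throughout, $q>d\ge2$ are constants and $m=q-d$. Implied constants may depend on $d$ and $q$. Families are finite, their members are nonempty, and convex sets are compact.

\begin{defn}
The {\bf piercing number} $\tau(\F)$ of a family $\F$ is the least size of a set of points meeting all its members. The {\bf fractional piercing number} $\tau^*(\F)$ is the least total weight of a nonnegative weighting of points that gives each member weight at least one. We write $\HD_d(p,q)$ and $\HD^*_d(p,q)$ for the suprema of $\tau$ and $\tau^*$ over families of at least $p$ convex sets in $\R^d$ with the $(p,q)$-property.
\end{defn}

If no point lies in more than $h$ members of $\F$, then $\tau(\F)\ge\tau^*(\F)\ge|\F|/h$.

Our construction is governed by a real parameter $\lambda$, always assumed to be sufficiently large. We set
$$\delta=\lambda^{-(q-1)},\qquad L=\ln\lambda .$$

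A {\it data point} is a point $z$ of the cube $Q=[0,1]^d$. Its first $d-1$ coordinates $x(z)$ are the independent variables, and its last coordinate $y(z)$ is the dependent variable. A {\it fit} is an affine function $f$ of the independent variables, and we abbreviate $f(x(z))$ to $f(z)$. The fits form a $d$-dimensional vector space. The {\it strip} of $f$ is
$$W(f)=\{z\in Q:\ |y(z)-f(z)|\le\delta\}.$$
We place no bound on the slope of $f$. Every strip meets each vertical line in a set of length at most $2\delta$.

\begin{defn}
Data points are {\bf nearly coplanar} if they lie in a common strip. A sequence of data points is {\bf free} if no $q$ of its entries are nearly coplanar.
\end{defn}

Let $v(z)=(1,x(z))\in\R^d$, so that $1\le|v(z)|\le\sqrt d$ and every fit is a linear function of $v(z)$. When we speak of spans, determinants, or linear combinations of data points, or of their distance from a span, we mean those of the vectors $v(z)$. If a $d$-tuple $T$ of data points is a basis, there is a unique fit $f_T$ with $f_T(t)=y(t)$ for all $t\in T$. We then write $W(T)=W(f_T)$.

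\begin{defn}
A probability measure on $Q$ is {\bf diffuse} if it has a density bounded by $\lambda^{d-1}$.
\end{defn}

\section{Nearly Coplanar Tuples}\label{tuples}

In this section $\nu$ is a diffuse measure, and $a(T)=\nu(W(T))$. All constants are independent of $\nu$. We will generate nearly coplanar tuples by drawing a basis $T$ and then drawing $m$ more points from its strip. We first check that the strip is often heavy.

\begin{lemma}\label{heavy}
There is a constant $C_0\ge1$ such that, with $\Lambda=C_0L$, a $d$-tuple $T$ of independent samples from $\nu$ satisfies $a(T)\ge\delta/\Lambda$ with probability at least $1/(2d+2)$.
\end{lemma}

\begin{proof}
Draw $t_0,\dots,t_d$ independently. Let $B=(t_0,\dots,t_{d-1})$, $T=(t_1,\dots,t_d)$, and $z=t_d$. Both tuples are almost surely bases. With probability at least $1/(d+1)$, $B$ has the largest absolute determinant among the $d$-element subsets of the sample. In that event, Cramer's rule shows that the coefficients of $z$ in the basis $B$ lie in $[-1,1]$. Let $\ell(z)$ be the coefficient of $t_0$, and let $r(z)=y(z)-f_B(z)$. We then have $|\ell(z)|\le1$ and $|r(z)|\le d+1$. Also
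$$f_T=f_B+\sigma(z)\,\ell,\qquad\text{where }\sigma(z)=r(z)/\ell(z).$$

Now fix $B$. The function $\ell$ is affine in $x$ and takes both values $0$ and $1$ on $Q$, so the set where $|\ell|\le\eta$ has volume $O(\eta)$. Since $\nu$ is diffuse, there is an integer $I=O(L)$, not depending on $B$, for which $\nu(|\ell|\le2^{-I})\le1/(4d+4)$.

For $0\le i<I$, consider the points $z$ with $2^{-i-1}<|\ell(z)|\le2^{-i}$ and $|r(z)|\le d+1$. Their values $\sigma(z)$ lie in an interval of length $4(d+1)2^i$. Divide these points into $O(1/\delta)$ classes, in each of which $\sigma$ varies by at most $2^i\delta$. If $z'$ is in the class of $z$, then
$$|y(z')-f_T(z')|=|\sigma(z')-\sigma(z)|\,|\ell(z')|\le\delta .$$
So $a(T)$ is at least the measure of the class of $z$. There are $O(L/\delta)$ classes in all. For large $C_0$, those of measure below $\delta/\Lambda$ therefore have total measure at most $1/(4d+4)$. Subtracting the two exceptional probabilities from $1/(d+1)$ gives the result.
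\end{proof}

The next lemma controls what happens when part of the basis is hidden and some other points of its strip are revealed. It assumes nothing about the concentration of $\nu$ near hyperplanes: a heavy strip contains more bases, but each of them gets less weight.

\begin{lemma}\label{exchange}
Let $F$ and $Z$ be tuples of $d-u$ and $u\ge1$ data points that together form a basis, and let $R\ge1$. Let $\mathcal Y$ be the set of $u$-tuples $Y$ such that
\begin{itemize}
\item $F\cup Y$ is a basis, $a(F\cup Y)>0$, and $Z\subset W(F\cup Y)$;
\item when any point of $Y$ is expanded in the basis $F\cup Z$, the coefficients of the points of $Z$ have absolute value at most $R$.
\end{itemize}
Then $\int_{\mathcal Y}a(F\cup Y)^{-u}\,d\nu^u(Y)=O(R^u)$.
\end{lemma}

\begin{proof}
For $Y\in\mathcal Y$, the residuals of $f_{F\cup Y}$ at the points of $Z$ form a vector in $[-\delta,\delta]^u$. Cut this cube into $\lceil2uR\rceil^u$ cubes of side at most $\delta/(uR)$, and divide $\mathcal Y$ into classes accordingly.

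Let $Y$ and $Y'$ be in the same class. The difference $f_{F\cup Y}-f_{F\cup Y'}$ vanishes on $F$ and has absolute value at most $\delta/(uR)$ on $Z$. It therefore has absolute value at most $\delta$ on $Y'$, which says that $Y'\subset W(F\cup Y)$. Thus the $\nu^u$-measure of a class is at most $a(F\cup Y)^u$ for every $Y$ in it, and each class contributes at most one to the integral.
\end{proof}

Define
$$s_0=(\Lambda^2\lambda)^m,\qquad w_0=1,\qquad w_i=(\Lambda^2\lambda^{d-1})^{-1/(d-i)}\quad(1\le i\le d-1).$$
For a function $g$ on $Q^q$ and a set $S$ of positions, let $g_S$ be the function of the entries in $S$ obtained by integrating $g$ over all other entries with respect to $\nu$.

\begin{lemma}\label{weights}
There is a nonnegative function $g$ on $Q^q$, vanishing except on nearly coplanar tuples, such that $1/(4d+4)\le\int g\,d\nu^q\le1$ and $\sup g_S=O(s_0^{|S|-1})$ for every nonempty $S$.
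\end{lemma}

\begin{proof}
Write a $q$-tuple as $(T,Z)$, where $T$ has $d$ entries and $Z$ has $m$. Set $g(T,Z)=a(T)^{-m}$ if the following conditions hold, and $g(T,Z)=0$ otherwise.
\begin{enumerate}
\item[(i)] $T$ is a basis and $a(T)\ge\delta/\Lambda$.
\item[(ii)] $Z\subset W(T)$.
\item[(iii)] For $1\le i\le d-1$, each entry of $Z$ is at distance at least $w_i$ from the span of any $i$ other entries of $(T,Z)$.
\end{enumerate}

The integral of $g$ is the probability of (i) and (iii) when $T$ is drawn from $\nu^d$ and the entries of $Z$ are then drawn independently from $\nu$ conditioned on $W(T)$. Given $T$ satisfying (i), and given the other entries of $Z$, the point $x(z)$ for an entry $z$ of $Z$ has density at most $2\delta\lambda^{d-1}/a(T)\le2\Lambda\lambda^{d-1}$. The set of $x\in[0,1]^{d-1}$ for which $(1,x)$ is within $w\le1$ of a given subspace of dimension at most $i$ has volume $O(w^{d-i})$. (To see this, scale the vectors $(1,x)$ by all factors in $[1/2,1]$; they sweep out part of a bounded piece of the $w$-neighborhood of the subspace.) Hence (iii) fails with conditional probability $O(1/\Lambda)$. The bounds on the integral now follow from Lemma~\ref{heavy}.

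To bound $g_S$, fix the $j=|S|$ entries in $S$. Let $T_0$ be those belonging to $T$, and $Z_0$ those belonging to $Z$. Let $\Omega$ consist of the other entries of $T$. Put $l=|Z_0|$ and $k=|\Omega|$, so that $j=d-k+l$. We may assume that $T_0$ is linearly independent and that (iii) holds among the fixed entries, as otherwise $g_S=0$. Each entry of $Z$ outside $S$ integrates to at most $a(T)$, so
\begin{equation}\label{marginal}
g_S\le\int a(T)^{-l}\,d\nu^k(\Omega),
\end{equation}
where the integral is over those $\Omega$ for which (i) holds and $Z_0\subset W(T)$. If $l=0$ this is at most one. Two cases remain.

Suppose first that $1\le l\le k$, so that $j\le d$. The fixed entries are linearly independent, and each point of $Z_0$ is at distance at least $w=w_{j-1}$ from the span of the others. Given $\Omega$, choose $d-j$ entries $B\subset\Omega$ to maximize $V=|\det(T_0\cup Z_0\cup B)|$. Let $F=T_0\cup B$, and let $Y=\Omega\setminus B$, which has $l$ entries. We claim that $F\cup Z_0$ is a basis, and that the coefficient condition of Lemma~\ref{exchange} holds with $R=d^{3/2}/w$.

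To prove the claim, let $z\in Z_0$ and $G=(T_0\cup Z_0)\setminus\{z\}$. Choose $d-j+1$ entries $B^*\subset\Omega$ to maximize $V^*=|\det(G\cup B^*)|$. We have $V^*>0$, because $G$ is independent and $G\cup\Omega$ contains the basis $T$. Expand $z$ in the basis $G\cup B^*$. Since $z$ is at distance at least $w$ from the span of $G$, some $b\in B^*$ has a coefficient of absolute value at least $w/d^{3/2}$. Replacing $b$ by $z$ shows that $V\ge V^*w/d^{3/2}>0$. By Cramer's rule, the coefficient of $z$ in the expansion of $t\in Y$ has absolute value
$$|\det(G\cup B\cup\{t\})|/V\le V^*/V\le R,$$
as claimed.

There are $O(1)$ choices for the positions of $B$. For each choice, fix $B$ and apply Lemma~\ref{exchange} to the integral over $Y$. By (\ref{marginal}), $g_S=O(w^{-l})$. For $j=1$ this is $O(1)$. For $2\le j\le d$ we have $(j-1)(d-j+1)\ge d-1$ and $l\le m$, so
$$w^{-l}=(\Lambda^2\lambda^{d-1})^{l/(d-j+1)}\le(\Lambda^2\lambda^{j-1})^m\le s_0^{j-1}.$$

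Suppose next that $l>k$, so that $j>d$. By (i), we can bound $l-k=j-d$ of the factors $a(T)^{-1}$ in (\ref{marginal}) by $\Lambda\lambda^{q-1}$ each. If $k=0$, no factors remain. Otherwise let $Z_1$ be any $k$ entries of $Z_0$. By (iii), $T_0\cup Z_1$ is a basis, in which each point of $Z_1$ is at distance at least $w_{d-1}$ from the span of the others. In the expansion of any data point, the coefficients of $Z_1$ are thus at most $\sqrt d/w_{d-1}$ in absolute value. Lemma~\ref{exchange}, with $F=T_0$ and $Y=\Omega$, gives
$$g_S=O\bigl((\Lambda\lambda^{q-1})^{j-d}(\Lambda^2\lambda^{d-1})^k\bigr).$$
Since $l\le m$, we have $k\le q-j$. The exponent of $\Lambda$ is therefore at most $2m$, and the exponent of $\lambda$ is at most
$$(q-1)(j-d)+(d-1)(q-j)=m(j-1).$$
Again $g_S=O(s_0^{j-1})$.
\end{proof}

We need one standard concentration bound.

\begin{lemma}[\cite{McD}]\label{mcd}
Let $M$ be a function of $s$ independent random variables that changes by at most one when any single variable is changed. Then $\Pr(M\le\E M-t)\le e^{-2t^2/s}$ for all $t\ge0$.
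\end{lemma}

\begin{theorem}\label{sample}
There is a constant $c>0$ such that, for every diffuse measure $\nu$ and every integer $s\ge s_0$, a sequence of $s$ independent samples from $\nu$ is free with probability at most $e^{-cs}$.
\end{theorem}

\begin{proof}
Give each ordered $q$-tuple of distinct indices the weight that $g$ assigns to the corresponding samples. Let $A$ be the total weight, and $A_i$ the total weight of the tuples containing index $i$. By Lemma~\ref{weights}, $\E A=\Omega(s^q)$.

There are $O(s^{2q-j})$ pairs of tuples sharing exactly $j\ge1$ indices. For such a pair, integrating first over the samples that belong only to the second tuple shows that the product of the two weights has expectation $O(s_0^{j-1})$. Since $s\ge s_0$, we get $\E\sum_iA_i^2=O(s^{2q-1})$.

Let $M$ be the least number of entries whose deletion makes the sequence free. Every tuple of positive weight contains a deleted entry, so $A\le(M\sum_iA_i^2)^{1/2}$ by the Cauchy--Schwarz inequality. A second application of that inequality gives
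$$\E M\ge(\E A)^2\Big/\,\E\sum_iA_i^2=\Omega(s).$$
Changing one sample changes $M$ by at most one, so Lemma~\ref{mcd} bounds the probability that $M=0$.
\end{proof}

\section{Free Sequences}\label{free}

Theorem~\ref{sample} saves only a constant factor per point, and we need a factor of nearly $\lambda^{d-1}$. We obtain it from the fact that the theorem applies to every diffuse measure. If free sequences were too common, then after revealing a few entries of a random free sequence, the next entries would behave like independent samples from a measure with a sizable diffuse part.

Define
$$s=\lceil8dLs_0\rceil,\qquad b=\lceil L^4\rceil,\qquad p_0=\lceil L\rceil\,b\,s,\qquad\Delta=\lambda^{d-1}/L^2 .$$
Then $p_0=\Theta(\lambda^mL^{2m+6})$.

\begin{theorem}\label{count}
A sequence of $p_0$ independent uniform points of $Q$ is free with probability at most $\Delta^{-p_0}$.
\end{theorem}

\begin{proof}
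Suppose that the probability is $\varphi>\Delta^{-p_0}$. Let $(X_1,\dots,X_{p_0})$ be uniformly distributed on the set of free sequences. This distribution is invariant under permutations, and its density is bounded. Let $\nu_t$ be the conditional distribution of $X_{t+1}$ given $X_1,\dots,X_t$, let $\rho_t$ be its density, and put
$$\kappa_t=\E\int_Q\rho_t\ln\rho_t .$$
This is the expected Kullback--Leibler divergence of $\nu_t$ from the uniform distribution, so $\kappa_t\ge0$. By symmetry and the convexity of divergence, $\kappa_t$ is nondecreasing in $t$. By the chain rule, $\sum_{t<p_0}\kappa_t=\ln(1/\varphi)<p_0\ln\Delta$. For $t\le bs\le p_0/L$ it follows that
\begin{equation}\label{kappa}
\kappa_t\le\frac{p_0\ln\Delta}{p_0-t}\le\ln\Delta+2d,
\end{equation}
where we have used $\ln\Delta\le dL$. Hence some $t\in\{0,s,\dots,(b-1)s\}$ satisfies $\kappa_{t+s}-\kappa_t=O(L/b)=O(L^{-3})$. Fix this $t$.

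Let $\pi$ be the conditional distribution of $(X_{t+1},\dots,X_{t+s})$ given $X_1,\dots,X_t$. All $s$ marginals of $\pi$ equal $\nu_t$, so the chain rule gives
$$\E\,\KL(\pi\,\|\,\nu_t^s)=\sum_{i=0}^{s-1}(\kappa_{t+i}-\kappa_t)=O(s/L^3).$$
Let $P$ be the probability that $s$ independent samples from $\nu_t$ form a free sequence. Because $\pi$ is concentrated on free sequences, $\ln(1/P)\le\KL(\pi\,\|\,\nu_t^s)$. Thus
\begin{equation}\label{small}
\E\ln(1/P)=O(s/L^3).
\end{equation}

We now bound the same expectation from below. Let $D=\lambda^{d-1}/(2dL)$, let $U\subset Q$ be the set where $\rho_t\le D$, and let $\beta=\nu_t(U)$. Since $\rho\ln\rho\ge-1$ for all $\rho\ge0$, we have $\int\rho_t\ln\rho_t\ge(1-\beta)\ln D-1$. The ratio $D/\Delta$ tends to infinity with $\lambda$, so (\ref{kappa}) implies
$$(1-\E\beta)\ln D\le\ln\Delta+2d+1\le\ln D-1 .$$
Therefore $\E\beta\ge1/\ln D\ge1/(dL)$, and the event $\beta\ge1/(2dL)$ has probability at least $1/(2dL)$.

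On this event, $\nu_t$ conditioned on $U$ has density at most $D/\beta\le\lambda^{d-1}$, so it is diffuse. By the Chernoff bound, at least $\beta s/2\ge s/(4dL)\ge s_0$ of $s$ independent samples from $\nu_t$ fall in $U$, except with probability $e^{-\beta s/8}$. Applying Theorem~\ref{sample} to the samples in $U$, we find that
$$P\le e^{-s/(16dL)}+e^{-cs/(4dL)},$$
and so $\ln(1/P)=\Omega(s/L)$. Off the event, $\ln(1/P)\ge0$. Thus $\E\ln(1/P)=\Omega(s/L^2)$, which contradicts (\ref{small}) for large $\lambda$.
\end{proof}

\section{Large Piercing Numbers}\label{lower}

We can now produce data that no single fit explains well, although every moderately large subset contains $q$ points that some fit does explain.

\begin{theorem}\label{data}
There is a set $X$ of $n=\lceil1/\delta\rceil$ data points such that every $d$ of them form a basis, every $p_0$ of them include $q$ nearly coplanar points, and no strip contains more than $2L$ of them.
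\end{theorem}

\begin{proof}
Choose the points independently and uniformly from $Q$. The first property holds almost surely. By Theorem~\ref{count}, the expected number of free subsets of size $p_0$ is at most
$$\binom n{p_0}\Delta^{-p_0}\le\Bigl(\frac{en}{p_0\Delta}\Bigr)^{p_0}.$$
This tends to zero, since $p_0\Delta=\Theta(\lambda^{q-1}L^{2m+4})$ and $n=\Theta(\lambda^{q-1})$.

Suppose that some strip contains more than $2L$ points. The fits whose strips contain all these points form a nonempty bounded polytope. A vertex $f$ of this polytope has residual $\pm\delta$ at $d$ of the points, and is determined by those points and the signs. There are at most $(2n)^d$ such choices. For each choice, the other $n-d$ points fall in $W(f)$ independently, each with probability at most $2\delta$. The probability that $h=\lceil L\rceil$ or more of them do so is at most $(2en\delta/h)^h\le(4e/h)^h$, which is smaller than any fixed power of $1/\lambda$. Since $2L\ge d+h$, the third property also holds with probability tending to one.
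\end{proof}

\begin{theorem}\label{main}
Let $q>d\ge2$ be constants. For all sufficiently large $p$ there is a family $\F$ of at least $p$ convex polytopes in $\R^d$, each with at most $2d+2$ facets, that has the $(p,q)$-property and satisfies
$$\tau(\F)\ge\tau^*(\F)=\Omega\bigl(p^{(q-1)/(q-d)}/\log^{8q}p\bigr).$$
\end{theorem}

\begin{proof}
Choose $\lambda=\Theta\bigl((p/\log^{2m+6}p)^{1/m}\bigr)$ so that $p_0\le p$, and take $X$ from Theorem~\ref{data}. We have $n\ge p$, because $q-1>m$. In the $d$-dimensional space of fits, associate with each $z\in X$ the slab
$$K_z=\{f:\ |y(z)-f(z)|\le\delta\}.$$
A collection of slabs has a common point exactly when its data points are nearly coplanar. So the slabs have the $(p,q)$-property, and no point lies in more than $2L$ of them. Intersect all the slabs with one cube, large enough to keep them distinct and to preserve every nonempty intersection. The resulting family has
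$$\tau^*(\F)\ge\frac n{2L}=\Omega\bigl(p^{(q-1)/m}/\log^{1+(2m+6)(q-1)/m}p\bigr).$$
The exponent of the logarithm is at most $1+8(q-1)<8q$.
\end{proof}

We have made no attempt to minimize the power of the logarithm. A more basic shortcoming is that the construction is random.

\begin{open}
Find explicit families with the $(p,d+1)$-property and piercing number $p^{d-o(1)}$.
\end{open}

\section{Matching Upper Bounds}\label{upper}

The following bound is due, for convex sets, to Keller, Smorodinsky, and Tardos~\cite{KST}. We include a short proof, in a form that also covers hyperplane transversals. Say that a family is {\it $d$-determined} if we can assign $O(1)$ points to each $d$-tuple of members, in such a way that every intersecting $q$-tuple has a common point assigned to one of its $d$-element subtuples. Tuples may contain repeated members.

\begin{lemma}\label{frac}
A $d$-determined family $\F$ with the $(p,q)$-property has $\tau^*(\F)=O(p^{(q-1)/(q-d)})$.
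\end{lemma}

\begin{proof}
Let $\beta=1/\tau^*(\F)$. By linear programming duality, there is a probability distribution on $\F$ under which each point is covered with probability at most $\beta$. Draw $2p$ members independently. Two given draws coincide with probability at most $\beta$. Any $q$ given draws intersect with probability $O(\beta^{q-d})$, since $q-d$ of them must contain a point assigned to the other $d$.

Delete one draw from each coinciding pair and each intersecting $q$-tuple. By the $(p,q)$-property, fewer than $p$ draws remain. So the expected number of deletions, which is $O(p^2\beta+p^q\beta^{q-d})$, exceeds $p$. It follows that $\beta=\Omega(p^{-(q-1)/(q-d)})$.
\end{proof}

\begin{lemma}[\cite{HW}; see \mbox{\cite[Chapter~10]{Mat}}]\label{net}
If a set system has bounded VC-dimension, then $\tau=O(\tau^*\log(2\tau^*))$.
\end{lemma}

\begin{theorem}\label{tight}
Let $q>d\ge2$ and $h\ge2d+2$ be constants. Then $\HD^*_d(p,q)$ equals $p^{(q-1)/(q-d)}$ up to a factor $\log^{O(1)}p$. The same is true of the largest piercing number of a family of at least $p$ polytopes in $\R^d$, each with at most $h$ facets, that has the $(p,q)$-property.
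\end{theorem}

\begin{proof}
Theorem~\ref{main} gives both lower bounds. The lexicographically smallest point of a nonempty intersection of compact convex sets in $\R^d$ is also the smallest point in the intersection of at most $d$ of them~\cite[Section~8.1]{Mat}. So every family of convex sets is $d$-determined, and Lemma~\ref{frac} applies. Polytopes with at most $h$ facets have bounded VC-dimension, so for them Lemma~\ref{net} applies as well.
\end{proof}

For arbitrary convex sets, a fractional piercing set can be rounded to a weak $\epsilon$-net with $\epsilon=1/\tau^*$~\cite{AK}. In the plane, Theorem~\ref{main} and Rubin's bound~\cite{R1} therefore give
$$p^2/\log^{O(1)}p\le\HD_2(p,3)\le p^{3+o(1)}.$$
In any dimension, a family beating our exponent would yield a point set whose weak $\epsilon$-nets need $\epsilon^{-1-\Omega(1)}$ points.

\begin{open}
Is $\HD_d(p,q)=p^{(q-1)/(q-d)+o(1)}$ for fixed $q>d\ge2$?
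\end{open}

\section{Connection to Hyperplane Transversals}\label{hyper}

We finish by returning to the primal setting of~\cite{AKal,BE}. A family of convex sets has the {\it $(p,q)$-property for hyperplanes} if among any $p$ members, some $q$ are met by one hyperplane. Alon and Kalai~\cite{AKal} showed that a bounded number of hyperplanes then suffices to meet all members.

\begin{theorem}
Let $q>d\ge2$ and $h\ge2$ be constants. Consider families of at least $p$ polytopes in $\R^d$, each with at most $h$ vertices, that have the $(p,q)$-property for hyperplanes. The number of hyperplanes needed in the worst case to meet all members is $p^{(q-1)/(q-d)}$, up to a factor $\log^{O(1)}p$.
\end{theorem}

\begin{proof}
For the lower bound, take $X$ as in the proof of Theorem~\ref{main}, and replace each data point by the vertical segment of length $2\delta$ centered on it. The graph of a fit $f$ meets exactly the segments whose centers lie in $W(f)$. So the segments have the $(p,q)$-property for hyperplanes, and a nonvertical hyperplane meets at most $2L$ of them. A vertical hyperplane meets at most $d-1$, since every $d$ data points form a basis. At least $n/(2L)$ hyperplanes are therefore needed.

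For the upper bound, represent each polytope by the set of hyperplanes meeting it. These sets are Boolean combinations of boundedly many linear conditions on the coefficients of a hyperplane, so they have bounded VC-dimension. By Lemmas~\ref{frac} and~\ref{net}, it remains to show that they are $d$-determined. Fix one hyperplane through each set of at most $d$ vertices, and assign to $d$ polytopes the hyperplanes fixed for their vertices.

Suppose that the zero set of a nonzero affine function $f$ meets $q$ of the polytopes. If all their vertices lie in one hyperplane, then at most $d$ vertices span the affine hull of them all, and the hyperplane fixed for those vertices contains all $q$ polytopes. Otherwise, consider the affine functions that are nonnegative at each vertex where $f\ge0$ and nonpositive at each vertex where $f\le0$. They form a pointed polyhedral cone containing $f$, and each of them vanishes somewhere on each of the $q$ polytopes. A function on an extreme ray of this cone vanishes at $d$ affinely independent vertices. Its zero set is the required assigned hyperplane.
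\end{proof}

\begin{open}
Does the same exponent hold for hyperplane transversals of arbitrary convex sets?
\end{open}

\end{document}
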